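\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{corollary}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}
\newcommand{\pt}{\hat{\otimes}}
\newcommand{\Ex}{\mathbb E}
\newcommand{\eps}{\varepsilon}

\title[Complemented subspaces of tensor products]{On the complemented
subspaces of the tensor product of three $C(K)$ or Hilbert spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finite dimensional normed space is
$(1+\eps)$-isomorphic to a $(1+\eps)$-complemented subspace of the
projective tensor product of any three infinite dimensional $C(K)$
spaces, and also of three Hilbert spaces. Two factors do not suffice.
It follows that, for $n\geq 3$, the space of $n$-linear forms on $C(K)$
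either is a Schur space or contains the dual of every separable Banach
space as a $1$-complemented subspace. It also follows that the spaces of
$n$-linear forms and of $n$-homogeneous polynomials, $n\geq3$, on
$C[0,1]$, $\ell_2$ and $L_p[0,1]$ ($1<p<\infty$) are all isomorphic to
Johnson's universal conjugate space.
\end{abstract}

\subjclass[2020]{46B28, 46B07, 46G25}
\keywords{Projective tensor product, complemented subspace, multilinear
form, spaces of continuous functions, Dunford-Pettis property}
\maketitle

\section{Introduction}

In \cite{BV}, Bombal and Villanueva showed that a projective tensor
product of two or more infinite dimensional $C(K)$ spaces has the
Dunford-Pettis Property (DPP) exactly when all the compact spaces are
scattered. The DPP is a restriction on complemented subspaces. So behind
their theorem lies the question of which spaces can be complemented in
these products and in their duals, the spaces of multilinear forms. We
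show that, with three factors, \emph{every} finite dimensional space can,
with constant arbitrarily close to $1$, and that the same is true for
three Hilbert spaces (Theorem \ref{main}). In both cases three is the
least possible number of factors. From this we deduce that, when
$n\geq3$ and $\pt_nC(K)$ fails the DPP, its dual contains a complemented
copy of the dual of every separable space. We also classify up to
isomorphism the spaces of multilinear forms, and of homogeneous
polynomials, on $C[0,1]$ and on $\ell_2$.

The closest earlier work is due to Cabello S\'anchez, P\'erez-Garc\'ia
and Villanueva \cite{CPV}. They found a complemented copy of $\ell_2$ in
$C(K_1)\pt C(K_2)$ when one of the infinite compact spaces is not
scattered, and uniformly complemented copies of the spaces $\ell_2^N$ in
$c_0\pt c_0$. Before that, Gonz\'alez and Guti\'errez \cite{GG} had
shown that $(c_0\pt c_0)^{**}$ fails the DPP. The tensor powers of $c_0$
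are mutually non-isomorphic \cite{CGS,CD}. Tensor products of $\ell_p$
spaces and their duals were studied by Arias and Farmer \cite{AF}.
Bri\"et, Naor and Regev \cite{BNR} proved that
$\ell_{p_1}\pt\ell_{p_2}\pt\ell_{p_3}$ has no finite cotype when
$\sum 1/p_i\leq1$, and recorded as open Pisier's question \cite{Pi2}
about three Hilbert spaces. Failure of cotype means that all finite
dimensional spaces embed uniformly, and it is contained in our theorem.
It gives no information about projections onto those spaces, as the
example of $c_0$ shows.

We say that a space $E$ is \emph{$\lambda$-complemented} in $X$ if there
are operators $\beta:E\to X$ and $T:X\to E$ with $T\beta=\mathrm{id}_E$
and $\|T\|\|\beta\|\leq\lambda$. Then $E$ is $\lambda$-isomorphic to the
range of a projection of norm at most $\lambda$. We call $X$
\emph{universal} if, for some $\lambda$, every finite dimensional space
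is $\lambda$-complemented in $X$. The following known facts will be used.

(a) A projective tensor product is $1$-complemented in any product
obtained from it by adding a non-zero factor. The $n$-fold symmetric
product of a space is complemented in the $(n+1)$-fold one \cite{Bl}.

(b) Grothendieck's theorem (see \cite{Pi3}): for every bounded bilinear
form $t$ on $C(K_1)\times C(K_2)$ there are probabilities $\mu,\nu$ with
$|t(f,g)|\leq K_G\|t\|\,\|f\|_{L_2(\mu)}\|g\|_{L_2(\nu)}$.

(c) The space $\ell_2\pt\ell_2$ has cotype $2$ \cite{To}.

(d) Johnson's theorem \cite{Jo}: let $C_1=(\sum G_k)_{\ell_1}$, where
$(G_k)$ is dense among the finite dimensional spaces for the
Banach-Mazur distance. The dual of every separable space is
$1$-complemented in $C_1^*$. A separable space has its dual isomorphic to
$C_1^*$ if and only if it contains a complemented copy of $C_1$.

(e) If $K$ is not scattered, it can be mapped continuously onto $[0,1]$
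\cite{PS}, so $C(K)$ contains $C[0,1]$ isometrically. Operators with
values in $L_\infty(\mu)$, $\mu$ a probability, extend to any superspace
with the same norm.

As for notation, scalars may be real or complex, and $K$, $K_i$ are
compact Hausdorff spaces. The $n$-fold projective tensor product of $X$
is $\pt_nX$, and $\pt_{n,s}X$ is its subspace of symmetric tensors. Their
duals are $\mathcal L^n(X)$ and $\mathcal L^n_s(X)$, and the latter is
isomorphic to the space of $n$-homogeneous polynomials on $X$. We
identify a multilinear map with its linearization. We put
$[M]=\{1,\ldots,M\}$. For a finite set $\Omega$, the symbols
$L_p(\Omega)$ and $\int$ refer to the uniform probability, and
$\ell_p(\Omega)$ to the counting measure. The unit vectors of
$\ell_\infty^M(\ell_1(A))$ are $e_{m,a}$, with $m\in[M]$ and $a\in A$.
The extreme points of its unit ball are the vectors
$\sum_m\theta_me_{m,a_m}$ with $|\theta_m|=1$.

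\section{The results}

Everything rests on the following lemma. It represents the points of a
given unit ball as averages of elementary tensors, in a way which is
linear in the point although the individual tensors are not.

\begin{lemma}\label{code}
Let $E\neq\{0\}$ be finite dimensional and let $\delta>0$. There is
$R>0$ such that, for every $M\geq2$, there are finite sets $A$ and
$\Omega$, an operator
$\beta_0:E\to\ell_\infty^M(\ell_1(A))\pt L_\infty(\Omega)$
and functions $\Phi_{m,a}:\Omega\to E$ ($m\in[M]$, $a\in A$) with the
following properties.

{\rm (i)} $\|\beta_0\|\leq1+\delta$.

{\rm (ii)} The linear map $\tau$ defined by
$\tau(e_{m,a}\otimes\psi)=\frac1M\int\psi\,\Phi_{m,a}$ satisfies
$\tau\beta_0=\mathrm{id}_E$.

{\rm (iii)} If $\phi\in B_{E^*}$, the $c_{m,a}$ are scalars and
$c_m=\sum_a|c_{m,a}|$, then
$$\Big\|\sum_{m,a}c_{m,a}\,\phi\circ\Phi_{m,a}\Big\|_{L_2(\Omega)}^2
\leq\Big(\sum_mc_m\Big)^2+R^2\sum_mc_m^2 .$$
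\end{lemma}

\begin{proof}
Fix a basis $b_1,\ldots,b_d$ of $E$ whose coordinate functionals
$x\mapsto x(j)$ have norm at most $1$. Choose a finite set
$\Sigma=-\Sigma\subset B_E$ with
$B_E\subset(1+\delta)\operatorname{conv}\Sigma$, and let $N=|\Sigma|$. In
the real case we choose its points with rational coordinates. Then there
is an integer $L$ (in the complex case, $L=2$) such that
$$x(j)=\frac1L\sum_{l\in\mathbb Z_L}s(x,j,l)\qquad
(x\in\Sigma,\ j\in[d])$$
for suitable scalars $s(x,j,l)$ of modulus one.

Let $\Pi$ be the set of pairs $p=(\pi,\eta)$, where $\pi:[N]\to\Sigma$
is a bijection and $\eta\in\mathbb Z_L$. On
$\Omega_0=[N]\times[d]\times\mathbb Z_L$ we define, for $p\in\Pi$ and
$k\in[N]$,
$$v_p(k',j,l)=s(\pi(k'),j,l+\eta),\qquad
h_k(k',j,l)=\begin{cases}Nd\,b_j&\text{if }k'=k,\\
0&\text{if }k'\neq k.\end{cases}$$
The functions $v_p$ have modulus one, and
\begin{equation}\label{read}
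\int_{\Omega_0}v_p\,h_k=\pi(k)\in B_E .
\end{equation}
We put $R=Nd\max_j\|b_j\|$, which does not depend on $M$.

Given $x\in\Sigma$, choose $(p,k)$ uniformly at random among the pairs
with $\pi(k)=x$. Then $p$ is uniform on $\Pi$ and $k$ is uniform on
$[N]$. Conditionally on $k$, the shift $\eta$ is uniform and independent
of $\pi$, and for $k'\neq k$ the point $\pi(k')$ is uniform on
$\Sigma\setminus\{x\}$. Since the points of $\Sigma$ add up to zero, we
get $\Ex[v_p\mid k]=q_k(x)$, where
$$q_k(x)(k',j,l)=\begin{cases}x(j)&\text{if }k'=k,\\
-x(j)/(N-1)&\text{if }k'\neq k.\end{cases}$$
This formula defines a \emph{linear} map $q_k:E\to L_\infty(\Omega_0)$.

Now let $\Omega=\Omega_0^M$ and $A=[N]\times\Pi^{M-1}$. When $a\in A$ is
paired with $m\in[M]$, we write it as $a=(k,(p_i)_{i\neq m})$. Define
\begin{align*}
\Phi_{m,a}&=\overline{v_{p_1}}\otimes\cdots\otimes h_k\otimes\cdots
\otimes\overline{v_{p_M}},\\
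\beta_0(x)&=\frac1{|A|}\sum_{m,a}e_{m,a}\otimes
\big(v_{p_1}\otimes\cdots\otimes q_k(x)\otimes\cdots\otimes v_{p_M}\big),
\end{align*}
where $h_k$ and $q_k(x)$ stand in the $m$-th place. Clearly $\beta_0$ is
linear.

Fix $x\in\Sigma$, take $M$ independent copies $(p_m,k_m)$ of the random
pair above, and put
$$a_m=(k_m,(p_i)_{i\neq m}),\qquad
\psi=v_{p_1}\otimes\cdots\otimes v_{p_M}.$$
Each $a_m$ is uniform on $A$, and $\Ex[\psi\mid a_m]$ is obtained from
$\psi$ by replacing $v_{p_m}$ with $q_{k_m}(x)$. Therefore
$$\beta_0(x)=\Ex\Big[\Big(\sum_me_{m,a_m}\Big)\otimes\psi\Big].$$
Both factors have norm one, so $\|\beta_0(x)\|\leq1$, and (i) follows.
By \eqref{read} we have $\int\psi\,\Phi_{m,a_m}=x$ for every $m$ and
every outcome. Hence $\tau\beta_0(x)=x$ on $\Sigma$, which gives (ii).

For (iii), note first that $\|\phi\circ\Phi_{m,a}\|_2\leq R$. If
$m\neq m'$, the inner product of $\phi\circ\Phi_{m,a}$ and
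$\phi\circ\Phi_{m',a'}$ is a product of $M$ integrals over $\Omega_0$.
Those in the places $m$ and $m'$ are, up to conjugation, of the form
$\phi(\int v_ph_k)$, so they have modulus at most $1$ by \eqref{read}.
The others are integrals of functions of modulus one. Thus the inner
product has modulus at most $1$, and (iii) follows by expanding the
square.
\end{proof}

For $C(K)$ spaces this lemma will be enough, because
$\ell_\infty^M(\ell_1(A))$ fits into two factors. By (c), it does not fit
into two Hilbert spaces. We will place it in three, with coordinate
functionals which have non-negative coefficients, and this will let us
use the third factor twice.

Let $D,D'$ be finite sets. For $u\in\pt_3\ell_2(D)$ and
$u'\in\pt_3\ell_2(D')$, let $u\boxtimes u'\in\pt_3\ell_2(D\times D')$ be
the tensor whose coefficients are the products of those of $u$ and $u'$.
Looking at elementary tensors, we see that
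$\|u\boxtimes u'\|\leq\|u\|\|u'\|$. We define $S\boxtimes S'$ for
trilinear forms in the same way, so that
$(S\boxtimes S')(u\boxtimes u')=S(u)S'(u')$. Call a form \emph{positive}
if all its coefficients are non-negative. It is known (see \cite{ZCH})
that
\begin{equation}\label{mult}
\|S\boxtimes S'\|\leq\|S\|\|S'\|\qquad\text{if $S$ is positive.}
\end{equation}
Indeed, writing $f_\alpha=f(\alpha,\cdot)$ and so on, we have
$$|(S\boxtimes S')(f,g,h)|\leq\|S'\|\sum_{\alpha,\alpha',\alpha''}
S(e_\alpha,e_{\alpha'},e_{\alpha''})
\|f_\alpha\|\|g_{\alpha'}\|\|h_{\alpha''}\|
\leq\|S'\|\|S\|\|f\|\|g\|\|h\| .$$

\begin{lemma}\label{hilb}
Let the scalars be complex, let $A$ be a finite set and let $M\geq2$.
There are a finite set $\Delta$, a contraction
$\gamma:\ell_\infty^M(\ell_1(A))\to\pt_3\ell_2(\Delta)$ and positive
trilinear forms $S_{m,a}$ on $\ell_2(\Delta)$ such that:

{\rm (i)} $S_{m,a}(\gamma e_{m',a'})$ equals $1$ if $(m,a)=(m',a')$, and
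$0$ otherwise;

{\rm (ii)} the forms $S_m=\sum_aS_{m,a}$ satisfy $\|S_m\|\leq3^{3/2}$;

{\rm (iii)} $\|\sum_mS_m\|\leq\sigma_M$, where
$\sigma_M=\sum_{j=1}^M(1+2/j)^{3/2}$.
\end{lemma}

\begin{proof}
Identify $A$ with a cyclic group. Let $D$ be the disjoint union of $A$
and $A^2$, and let $c=3^{-3/2}$. For $\kappa\in A^3$ consider the unit
vectors of $\ell_2(D)$
$$x_i=e_{\kappa_i},\qquad y_1=e_{(\kappa_2,\kappa_3)},\quad
y_2=e_{(\kappa_3,\kappa_1)},\quad y_3=e_{(\kappa_1,\kappa_2)},$$
and the tensors
$$W_\kappa=y_1\otimes x_2\otimes x_3+x_1\otimes y_2\otimes x_3
+x_1\otimes x_2\otimes y_3,\qquad Y_\kappa=y_1\otimes y_2\otimes y_3 .$$
For $|\zeta|=1$ the tensor
$u(\zeta)=\bigotimes_{i=1}^3(\sqrt{2/3}\,x_i+\zeta\sqrt{1/3}\,y_i)$ has
norm one, and
$$\frac{u(\zeta)-u(-\zeta)}{2\zeta}=2c\,W_\kappa+\zeta^2c\,Y_\kappa .$$
Given $a\in A$, we average this identity over the $\kappa$ with
$\kappa_1+\kappa_2+\kappa_3=a$. Each term of $W_\kappa$ involves only two
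of the $\kappa_i$, and any two of them are uniformly distributed on
$A^2$. So the average $w$ of $2cW_\kappa$ does not depend on $a$. If
$z_a$ is the average of $cY_\kappa$, we obtain
\begin{equation}\label{disc}
\|w+\zeta z_a\|\leq1\qquad(a\in A,\ |\zeta|=1).
\end{equation}

Next we define positive forms on $\ell_2(D)$ by
\begin{align*}
P(f,g,h)&=\frac{\sqrt3}2\sum_{s,t\in A}\big(f(s,t)g(s)h(t)
+f(t)g(s,t)h(s)+f(s)g(t)h(s,t)\big),\\
Q_a(f,g,h)&=\sum_{\kappa_1+\kappa_2+\kappa_3=a}
f(\kappa_2,\kappa_3)g(\kappa_3,\kappa_1)h(\kappa_1,\kappa_2).
\end{align*}
Then $P(w)=1$, $P(z_a)=Q_a(w)=0$ and $Q_a(z_{a'})=c\,\delta_{aa'}$. The
form $\sum_aQ_a$ is the trace of a product of three matrices, and these
carry the Hilbert-Schmidt norm. Hence $\|\sum_aQ_a\|\leq1$.

We claim that $\|P\|\leq1$. Let $f,g,h$ be unit vectors. Denote by
$f_0,f_1$ the norms of the restrictions of $f$ to $A$ and to $A^2$, and
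similarly for $g$ and $h$. Then
$$|P(f,g,h)|\leq\frac{\sqrt3}2\,(f_1g_0h_0+f_0g_1h_0+f_0g_0h_1).$$
Write $g_0=\cos s$, $h_0=\cos t$ with $s,t\in[0,\pi/2]$, and let
$y=\cos(s+t)$. By the Cauchy-Schwarz inequality, the square of the last
bracket is at most
$$\cos^2s\cos^2t+\sin^2(s+t)\leq\frac{(1+y)^2}4+1-y^2
=\frac43-\frac34\Big(y-\frac13\Big)^2\leq\frac43 ,$$
which proves the claim.

Let $\Delta=D^M$ and, with $z_a$ and $Q_a$ in the $m$-th place,
$$\gamma e_{m,a}=w\boxtimes\cdots\boxtimes z_a\boxtimes\cdots\boxtimes w,
\qquad
S_{m,a}=c^{-1}P\boxtimes\cdots\boxtimes Q_a\boxtimes\cdots\boxtimes P .$$
Property (i) is immediate, and (ii) follows from \eqref{mult}. If
$|\theta_m|=1$ for all $m$, then
$$\gamma\Big(\sum_m\theta_me_{m,a_m}\Big)=\int_{\mathbb T}\bar\zeta\,
(w+\zeta\theta_1z_{a_1})\boxtimes\cdots\boxtimes
(w+\zeta\theta_Mz_{a_M})\,d\zeta ,$$
where $d\zeta$ is the Haar probability. So $\gamma$ is a contraction by
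\eqref{disc}.

It remains to prove (iii). By positivity it is enough to consider
non-negative unit vectors $f,g,h\in\ell_2(\Delta)$. Fix a set
$J\subset[M]$ with $j\geq1$ elements. For $\alpha\in\Delta$ let
$I(\alpha)=\{m\in J:\alpha_m\in A^2\}$. For $m\in J$ put
$$f^m(\alpha)=\begin{cases}f(\alpha)\,|I(\alpha)|^{-1/2}&
\text{if }m\in I(\alpha),\\0&\text{otherwise,}\end{cases}$$
and define $g^m,h^m$ likewise. Then $\sum_{m\in J}\|f^m\|^2\leq1$, and
the same holds for $g$ and $h$. Thus there is $m\in J$ with
$\|f^m\|^2+\|g^m\|^2+\|h^m\|^2\leq3/j$, and for this $m$ we have
$\|f^m\|\|g^m\|\|h^m\|\leq j^{-3/2}$.

Suppose that the coefficient of $S_m$ at $(\alpha,\alpha',\alpha'')$ is
not zero. Then $m$ belongs to all three sets $I(\alpha)$, $I(\alpha')$,
$I(\alpha'')$, and every other element of $J$ belongs to exactly one.
Their cardinalities add up to $j+2$, so the product of the cardinalities
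is at most $((j+2)/3)^3$. Using (ii) we get
$$S_m(f,g,h)\leq\Big(\frac{j+2}3\Big)^{3/2}S_m(f^m,g^m,h^m)
\leq\Big(1+\frac2j\Big)^{3/2}.$$
Since $J$ was arbitrary, the $j$-th largest of the numbers $S_m(f,g,h)$,
$m\in[M]$, is at most $(1+2/j)^{3/2}$. Summing over $j$ gives (iii).
\end{proof}

We come to the main theorem.

\begin{theorem}\label{main}
Let $E$ be a finite dimensional normed space and let $\eps>0$. Then $E$
is $(1+\eps)$-complemented in $C(K_1)\pt C(K_2)\pt C(K_3)$ for all
infinite $K_1,K_2,K_3$, and in $\ell_2\pt\ell_2\pt\ell_2$. More
precisely:

{\rm (1)} There are finite sets $\Omega_i$, an operator
$\beta:E\to L_\infty(\Omega_1)\pt L_\infty(\Omega_2)\pt L_\infty(\Omega_3)$
with $\|\beta\|\leq1+\eps$, and a left inverse $T$ of $\beta$ such that
$$\|T(f,g,h)\|\leq\|f\|_\infty\|g\|_2\|h\|_2 .$$

{\rm (2)} There are finite dimensional Hilbert spaces $H_i$, an operator
$\beta:E\to H_1\pt H_2\pt H_3$ with $\|\beta\|\leq1+\eps$, and a left
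inverse $T$ of $\beta$ with $\|T\|\leq1$.
\end{theorem}

\begin{proof}
Each $\ell_\infty^N$ is $1$-complemented in $C(K)$ when $K$ is infinite,
so it suffices to prove (1) and (2). Choose $\delta$ with
$(1+\delta)^2\leq1+\eps$ and apply Lemma \ref{code}. In both cases we
construct $\beta$ with $\|\beta\|\leq1+\delta$, and a left inverse $T$
which satisfies the required estimate up to a constant that tends to $1$
as $M\to\infty$. Taking $M$ large and rescaling $\beta$ and $T$ then
finishes the proof.

(1) Let $\Omega_1=\Omega_2=[M]\times\{-1,1\}^A$ and $\Omega_3=\Omega$.
Put
$$r_{m,a}(m',\omega)=\delta_{mm'}\,\omega_a,\qquad
\hat f(m,a)=\int f(m,\omega)\,\omega_a\,d\omega ,$$
and let $\gamma e_{m,a}=r_{m,a}\otimes r_{m,a}$. If the $\epsilon_m$ are
independent random signs, then
$$\gamma\Big(\sum_m\theta_me_{m,a_m}\Big)
=\Ex\Big[\Big(\sum_m\epsilon_m\theta_mr_{m,a_m}\Big)\otimes
\Big(\sum_m\epsilon_mr_{m,a_m}\Big)\Big].$$
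So $\gamma$ is a contraction from $\ell_\infty^M(\ell_1(A))$ into
$L_\infty(\Omega_1)\pt L_\infty(\Omega_2)$. Let
$\beta=(\gamma\otimes\mathrm{id})\beta_0$ and
$$T(f,g,h)=\sum_{m,a}\hat f(m,a)\hat g(m,a)\,\tau(e_{m,a}\otimes h).$$
Then $T(\gamma\otimes\mathrm{id})=\tau$, and so $T\beta=\mathrm{id}_E$.
By Bessel's inequality,
$$c_m=\sum_a|\hat f(m,a)\hat g(m,a)|\leq\|f\|_\infty\|g(m,\cdot)\|_2 ,$$
whence $\sum_mc_m^2\leq M\|f\|_\infty^2\|g\|_2^2$. For $\phi\in B_{E^*}$,
Lemma \ref{code}(iii) now gives
$$|\phi(T(f,g,h))|^2\leq\frac{\|h\|_2^2}{M^2}\,(M+R^2)\sum_mc_m^2
\leq\Big(1+\frac{R^2}M\Big)\|f\|_\infty^2\|g\|_2^2\|h\|_2^2 .$$

(2) Suppose first that the scalars are complex, and take $\Delta$,
$\gamma$ and $S_{m,a}$ from Lemma \ref{hilb}. Let
$H_1=H_2=\ell_2(\Delta)$ and $H_3=\ell_2(\Delta;L_2(\Omega))$. The map
$$\iota:\big(\pt_3\ell_2(\Delta)\big)\pt L_\infty(\Omega)\to
H_1\pt H_2\pt H_3$$
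which sends $f\otimes g\otimes h\otimes\psi$ to
$f\otimes g\otimes(h(\alpha)\psi)_{\alpha\in\Delta}$ is a contraction.
Let $\beta=\iota(\gamma\otimes\mathrm{id})\beta_0$ and
$$T(f,g,F)=\sum_{\alpha\in\Delta}\sum_{m,a}S_{m,a}(f,g,e_\alpha)\,
\tau(e_{m,a}\otimes F(\alpha)).$$
Then $T\iota(u\otimes\psi)=\sum_{m,a}S_{m,a}(u)\,\tau(e_{m,a}\otimes\psi)$.
By Lemma \ref{hilb}(i) we get $T\iota(\gamma\otimes\mathrm{id})=\tau$,
and so $T\beta=\mathrm{id}_E$.

Let $f,g,F$ be unit vectors and $\phi\in B_{E^*}$. By positivity,
$$\sum_a|S_{m,a}(f,g,e_\alpha)|\leq S_m(|f|,|g|,e_\alpha).$$
We use the Cauchy-Schwarz inequality, then Lemma \ref{code}(iii) for each
$\alpha$, and finally Lemma \ref{hilb}:
\begin{align*}
|\phi(T(f,g,F))|^2&\leq\frac1{M^2}\sum_\alpha\Big\|\sum_{m,a}
S_{m,a}(f,g,e_\alpha)\,\phi\circ\Phi_{m,a}\Big\|_2^2\\
&\leq\frac1{M^2}\sum_\alpha\Big[\Big(\sum_mS_m(|f|,|g|,e_\alpha)\Big)^2
+R^2\sum_mS_m(|f|,|g|,e_\alpha)^2\Big]\\
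&\leq\frac{\sigma_M^2}{M^2}+\frac{27R^2}M .
\end{align*}
Since $\sigma_M/M\to1$, this settles the complex case.

If $E$ is real, norm its complexification by
$\|x+iy\|=\max_t\|x\cos t-y\sin t\|$. Then $E$ is $1$-complemented in it
over $\mathbb R$. So it is enough to see that the complex product
$H_1\pt H_2\pt H_3$ is $1$-complemented, over $\mathbb R$, in the product
of the underlying real Hilbert spaces. The real trilinear map
$$(x,y,z)\mapsto\int_{\mathbb T}\int_{\mathbb T}
(\zeta x)\otimes_{\mathbb R}(\xi y)\otimes_{\mathbb R}
(\overline{\zeta\xi}\,z)\,d\zeta\,d\xi$$
takes the same value at $(ix,y,z)$, $(x,iy,z)$ and $(x,y,iz)$. It
therefore defines a real linear contraction on the complex product. This
is a right inverse of the canonical contraction from the real product
onto the complex one.
\end{proof}

\begin{remark}
Lemma \ref{code} is modelled on the ``cut and choose'' technique of
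cryptography and on two-prover zero-knowledge proofs \cite{BGKW}. The
function $v_p$ is a shuffled table of $\Sigma$, and $k$ points to the row
that contains $x$. The index $a_m$ discloses all the tables but one, and
only the pointer for that one. Linearity of $\beta_0$ plays the part of
zero knowledge, and (iii) that of soundness. Coding theory was first
applied to threefold tensor products in \cite{BNR}. The map $\gamma$ in
the proof of (1) is a block version of Varopoulos' diagonal embedding
\cite{Va}. The form $P$ is a labelled version of the $W$ tensor of quantum
information theory, whose norm is well known \cite{WG}.
\end{remark}

For two factors, Grothendieck's theorem rules out such a result.

\begin{prop}\label{two}
The space $C(K_1)\pt C(K_2)$ is never universal. In fact, the spaces
$\ell_1^r(\ell_\infty^s)$ are not uniformly complemented in it.
\end{prop}

\begin{proof}
By means of partitions of unity, the identity of $C(K_i)$ is the
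pointwise limit of a net of operators that factor contractively through
spaces $\ell_\infty^N$. So, if the statement were false, there would be
$\lambda$ such that every $E=\ell_1^r(\ell_\infty^s)$ is
$\lambda$-complemented in $C(F_1)\pt C(F_2)$ for some finite sets
$F_1,F_2$. Put $\Lambda=K_G\lambda$. Fix an integer $r>(6\Lambda)^2$, let
$\theta=(6\Lambda r)^2$, and take $s>(3C\Lambda\theta)^2$, where $C$ is
the cotype $2$ constant of $\ell_2\pt\ell_2$.

Choose $\beta$ and $T$ for this $E$ with $\|\beta\|\leq1$ and
$\|T\|\leq\lambda$. For $j\in[r]$ and $i\in[s]$ let
$u_{ji}=\beta e_{ji}$ and $t_{ji}=e_{ji}^*T$. Then $t_{ji}(u_{ji})=1$,
and for all choices of signs and of indices $i_1,\ldots,i_r$,
$$\Big\|\sum_i\pm u_{ji}\Big\|\leq1,\qquad
\Big\|\sum_j\pm t_{ji_j}\Big\|\leq\lambda .$$
Let $\mu_{ji},\nu_{ji}$ be the probabilities given by (b) for $t_{ji}$,
and let $\mu,\nu$ be their averages over all $(j,i)$. Put
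$$U_{ji}=\{x\in F_1:\mu_{ji}(x)>\theta\mu(x)\},\qquad
V_{ji}=\{y\in F_2:\nu_{ji}(y)>\theta\nu(y)\}.$$
Then $\mu(U_{ji})\leq1/\theta$ and $\nu(V_{ji})\leq1/\theta$.

We split $u_{ji}$, as a function on $F_1\times F_2$, into its
restrictions to $U_{ji}\times F_2$, to $U_{ji}^c\times V_{ji}$ and to
$U_{ji}^c\times V_{ji}^c$. Each piece has norm at most $1$. The value of
$t_{ji}$ on the third piece has modulus at most
$\Lambda\theta\|u_{ji}\|_{L_2(\mu)\pt L_2(\nu)}$. By (c), the mean of this
bound over $i$ is at most $C\Lambda\theta/\sqrt s<1/3$. Hence, for one of
the first two pieces, the modulus of the value of $t_{ji}$ has mean at
least $1/3$ over $(j,i)$. We assume that this is the first piece; the
other case is the same with the two variables exchanged. Then there are
functions $f_{ji},g_{ji}$, bounded by $1$, such that $f_{ji}$ is
supported by $U_{ji}$ and the numbers $t_{ji}(f_{ji},g_{ji})$ are
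non-negative with mean at least $1/3$.

Choose $i_1,\ldots,i_r$ independently and uniformly in $[s]$, and let
$Z_j=\bigcup_{l\neq j}U_{li_l}$. Put $t_j=t_{ji_j}$, $g_j=g_{ji_j}$ and
$f_j=f_{ji_j}1_{Z_j^c}$. The $f_j$ have disjoint supports. Since
$\Ex\mu_{ji_j}\leq r\mu$ and $Z_j$ is independent of $i_j$, we have
$\Ex\,\mu_{ji_j}(Z_j)\leq r^2/\theta$. Therefore
$$\Ex|t_j(f_{ji_j}-f_j,g_j)|\leq\Lambda r/\sqrt\theta=1/6 ,$$
and for some choice of the indices $|\sum_jt_j(f_j,g_j)|\geq r/6$.

On the other hand, let $t_\epsilon=\sum_j\epsilon_jt_j$, with independent
random signs $\epsilon_j$. Applying (b) to each $t_\epsilon$ and using the
Cauchy-Schwarz inequality, we obtain
$$\Big|\sum_jt_j(f_j,g_j)\Big|
=\Big|\Ex\sum_j\epsilon_jt_\epsilon(f_j,g_j)\Big|
\leq\Lambda\Big\|\sum_j|f_j|^2\Big\|_\infty^{1/2}
\Big\|\sum_j|g_j|^2\Big\|_\infty^{1/2}\leq\Lambda\sqrt r .$$
This contradicts the choice of $r$.
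\end{proof}

Together with (a) and (c), these results determine the number of factors
that is needed.

\begin{corollary}\label{three}
Let $K_1,\ldots,K_n$ be infinite. Then $C(K_1)\pt\cdots\pt C(K_n)$ is
universal if and only if $n\geq3$. The same is true of $\pt_n\ell_2$.
\end{corollary}

We now pass to infinite dimensional subspaces and to symmetric products.
A statement like Theorem \ref{main} for all separable spaces cannot hold
in $\pt_3C(K)$ or $\pt_3\ell_2$, which have the approximation property.
It does hold in their duals, for the duals of separable spaces.

\begin{theorem}\label{global}
Let $n\geq3$, and let $X$ be a Banach space which contains a copy of
$C[0,1]$ or a complemented copy of $\ell_2$. Then $\pt_nX$ and
$\pt_{n,s}X$ contain complemented copies of $C_1$.

If $X=C(K)$ with $K$ not scattered, or $X=\ell_2$, then the dual of every
separable Banach space is isometric to a $1$-complemented subspace of
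$\mathcal L^n(X)$.
\end{theorem}

\begin{proof}
By (a) we may take $n=3$. Let $(E_k)$ be any sequence of finite
dimensional spaces. Apply Theorem \ref{main} to $E_k$ with $\eps=1/k$,
using part (1) if $X$ contains $C[0,1]$ and part (2) otherwise. We obtain
operators $\beta_k:E_k\to Z_{k1}\pt Z_{k2}\pt Z_{k3}$ with left inverses
$T_k$. Here $Z_{ki}$ is either a space $L_\infty(\Omega_{ki})$ or a
Hilbert space, and in the second case $\|\cdot\|_2$ will denote its norm.

We need contractions $J_{ki}:Z_{ki}\to X$, operators $P_{ki}:X\to Z_{ki}$
and a constant $\lambda$ such that $P_{ki}J_{ki}=\mathrm{id}$,
$P_{ki}J_{k'i'}=0$ for $(k,i)\neq(k',i')$, and
$$\|P_{ki}x\|\leq\lambda\|x\|,\qquad
\sum_k\|P_{ki}x\|_2^2\leq\lambda^2\|x\|^2\qquad(x\in X).$$
In the Hilbert case we place the $Z_{ki}$ in the complemented copy of
$\ell_2$ as mutually orthogonal subspaces.

In the other case, let $\Gamma=\prod_{k,i}(\{-1,1\}\times\Omega_{ki})$,
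with coordinates $(\epsilon_{ki},\omega_{ki})$ and product probability
$\mu$. This is a compact metrizable space, so there is an isomorphic
embedding $J:C(\Gamma)\to X$ with $\|J\|\leq1$. By (e) there is an
operator $\rho:X\to L_\infty(\mu)$ such that $\rho J$ is the natural
inclusion. We put
$$J_{ki}f=J\big(\epsilon_{ki}f(\omega_{ki})\big),\qquad
P_{ki}x=\Ex\big[\epsilon_{ki}\,\rho x\mid\omega_{ki}\big].$$
The subspaces $\epsilon_{ki}L_2(\Omega_{ki})$ of $L_2(\mu)$ are mutually
orthogonal, so these operators are as required, with $\lambda=\|\rho\|$.
Note that we can take $\lambda=1$ if $X=\ell_2$ and, by (e), if $X=C(K)$
with $K$ not scattered.

Define $\tilde\beta_k=(J_{k1}\otimes J_{k2}\otimes J_{k3})\beta_k$ and
$$\tilde T(x,y,z)=\big(T_k(P_{k1}x,P_{k2}y,P_{k3}z)\big)_k .$$
Then $\|\tilde\beta_k\|\leq1+1/k$, and
$$\sum_k\|T_k(P_{k1}x,P_{k2}y,P_{k3}z)\|
\leq\lambda\|x\|\sum_k\|P_{k2}y\|_2\|P_{k3}z\|_2
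\leq\lambda^3\|x\|\|y\|\|z\| .$$
So $\tilde T$ maps $\pt_3X$ boundedly into $(\sum E_k)_{\ell_1}$, and
$\tilde T\tilde\beta_k$ is the inclusion of the $k$-th summand. The
$\tilde\beta_k$ define an operator $\tilde\beta$ on
$(\sum E_k)_{\ell_1}$ with $\tilde T\tilde\beta=\mathrm{id}$. Let
$\operatorname{sym}$ be the symmetrization projection of $\pt_3X$. Since
$P_{ki}J_{k'i'}=0$ for $i\neq i'$, only the identity permutation
contributes to $\tilde T\operatorname{sym}\tilde\beta$, which therefore
equals $\frac16\mathrm{id}$. Taking $E_k=G_k$ proves the first assertion.

For the second we follow the argument of \cite{Jo}, with $\lambda=1$. Let
$Y$ be separable, and let $(E_k)$ be an increasing sequence of finite
dimensional subspaces of $Y$ with dense union. If
$q:(\sum E_k)_{\ell_1}\to Y$ is the summation map, then
$(q\tilde T)^*:Y^*\to\mathcal L^3(X)$ is a contraction. Let $\mathcal U$
be a free ultrafilter on $\mathbb N$. For $t\in\mathcal L^3(X)$ the
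formula
$$y\mapsto\lim_{k,\mathcal U}t(\tilde\beta_ky)\qquad
\Big(y\in\bigcup_kE_k\Big)$$
defines an element of $Y^*$ of norm at most $\|t\|$. This gives a
contraction $\mathcal L^3(X)\to Y^*$ which is a left inverse of
$(q\tilde T)^*$.
\end{proof}

When $K$ is scattered, $\mathcal L^n(C(K))$ is a Schur space (see
\cite{BV}). So the alternative found in \cite{BV} takes the following
form.

\begin{corollary}
Let $n\geq3$. Either $\mathcal L^n(C(K))$ is a Schur space, or it contains
the dual of every separable Banach space, and in particular every
separable reflexive space, as a $1$-complemented subspace. The first case
occurs if and only if $K$ is scattered.
\end{corollary}

\begin{corollary}
Let $X$ be a separable space as in Theorem \ref{global}, for instance
$C[0,1]$, $\ell_2$ or $L_p[0,1]$ with $1<p<\infty$. Then, for every
$n\geq3$, both $\mathcal L^n(X)$ and $\mathcal L^n_s(X)$ are isomorphic
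to $C_1^*$.

If $X$ is $C[0,1]$ or $\ell_2$, then $\mathcal L^m(X)$ and
$\mathcal L^n(X)$ are isomorphic if and only if $m=n$ or $m,n\geq3$. The
same holds for the spaces of homogeneous polynomials.
\end{corollary}

\begin{proof}
The first assertion follows from Theorem \ref{global} and (d). Let $X$ be
$C[0,1]$ or $\ell_2$. For $n\leq2$, Corollary \ref{three} shows that
neither $\pt_nX$ nor its complemented subspace $\pt_{n,s}X$ contains a
complemented copy of $C_1$. By (d), their duals are not isomorphic to
$C_1^*$.

It remains to separate $n=1$ from $n=2$. The space $\ell_2$ is reflexive,
while $\mathcal L^2(\ell_2)$ and $\mathcal L^2_s(\ell_2)$ contain
$\ell_\infty$. The space $C[0,1]^*$ has the DPP, while
$\mathcal L^2(C[0,1])$ and $\mathcal L^2_s(C[0,1])$ do not, because their
preduals fail it \cite{BV}.
\end{proof}

\begin{remark}
For $c_0$ the same phenomenon appears one dual later. Apply Theorem
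\ref{main}(1) to the spaces $G_k^*$, and place the resulting spaces
$L_\infty(\Omega_{ki})$ on disjoint sets of coordinates of $c_0$. Let
$\epsilon_k,\epsilon_k'$ be independent random signs. For finite sums we
have
$$\sum_kf_k\otimes g_k\otimes h_k=\Ex\Big[\Big(\sum_k\epsilon_kf_k\Big)
\otimes\Big(\sum_k\epsilon_k'g_k\Big)\otimes
\Big(\sum_k\epsilon_k\epsilon_k'h_k\Big)\Big].$$
By convexity, the norm of a block diagonal tensor is the largest of the
norms of its blocks. It follows that $(\sum G_k^*)_{c_0}$ is complemented
in $\pt_nc_0$ for $n\geq3$. So $C_1$ is complemented in
$\mathcal L^n(c_0)$, which is separable, being the injective tensor
product of $n$ copies of $\ell_1$. By (d), the biduals of the spaces
$\pt_nc_0$, $n\geq3$, are all isomorphic to $C_1^*$, although the spaces
themselves are mutually non-isomorphic \cite{CD}.
\end{remark}

The precise form of Theorem \ref{main} allows us to mix the two kinds of
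factors, and to replace them by much more general ones.

\begin{theorem}
Let $n\geq3$, and let $X_1,\ldots,X_n$ be non-zero Banach spaces. Suppose
that three of them satisfy at least one of the following conditions, not
necessarily the same:

i) the space contains the spaces $\ell_\infty^N$ uniformly;

ii) the spaces $\ell_2^N$ are uniformly complemented in it.

\noindent Then $X_1\pt\cdots\pt X_n$ is universal.
\end{theorem}

\begin{proof}
By (a) we may take $n=3$. If all three spaces satisfy ii), we use Theorem
\ref{main}(2). Otherwise we may assume that $X_1$ satisfies i). By the
Hahn-Banach theorem, i) implies that the spaces $\ell_\infty^N$ are
uniformly complemented. So the identity of $L_\infty(\Omega_1)$ factors
through $X_1$. For $i=2,3$, either condition implies that the formal
identity $L_\infty(\Omega_i)\to L_2(\Omega_i)$ factors through $X_i$. The
constants do not depend on the finite sets $\Omega_i$. Tensoring these
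three factorizations and inserting them between the operators $\beta$ and
$T$ of Theorem \ref{main}(1), we factor the identity of any finite
dimensional space through $X_1\pt X_2\pt X_3$ with a uniform bound.
\end{proof}

Condition i) holds for infinite dimensional $C^*$-algebras, for the disc
algebra and for $H^\infty$. Condition ii) holds for the trace class and
for every infinite dimensional space of non-trivial type \cite{FT,Pi1},
in particular for $\ell_p$ and $L_p[0,1]$ when $1<p<\infty$. Some
hypothesis is necessary, since a projective tensor product of $L_1$
spaces is again an $L_1$ space.

\end{document}
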